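\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\s}{\sigma}
\newcommand{\e}{\varepsilon}
\renewcommand{\l}{\lambda}
\newcommand{\g}{\gamma}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\DC}{DC}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\word}{word}

\begin{document}

\title[Digit changes of algebraic numbers]{Digit changes of algebraic numbers and the Fourier transform of self-similar measures}
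\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{11A63, 11J81, 11K16, 28A80, 42A38}
\keywords{Digit changes; Algebraic numbers; Pisot and Salem numbers; Fourier decay of self-similar measures}

\begin{abstract}
We prove that the number of digit changes among the first $N$ digits of an irrational algebraic number, in any integer base, grows faster than every power of $\log N$. The exponent obtained from the Subspace Theorem is $3/2$. The result extends to Pisot and Salem bases. It gives a transcendence criterion for series with arbitrary signs, and bounds for the Fourier transform of self-similar measures along geometric progressions. The proof uses no form of Roth's theorem. It is based on the Frobenius map, the additive structure of sparse sets and Ramsey's theorem.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Write $\|x\|$ for the distance from $x$ to $\Z$. For $\l>1$ and $x,\e>0$, Varj\'u and Yu \cite{VY} count the \emph{digit changes} of $x$ in base $\l$ by
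\[
\DC(x,\l,\e)=\#\{t\in\Z_{\ge0}: x\l^{-t}\ge1,\ \|x\l^{-t}\|>\e\}.
\]
They showed that this quantity controls the Fourier transform of self-similar measures whose contraction ratios are powers of $\l^{-1}$. They also proved \cite[Theorem 1.10]{VY} that
\begin{equation}\label{eq:VY}
\DC(x,\l,\e)+\DC(\g x,\l,\e)\ge c\log\log x
\end{equation}
for some $c,\e>0$ and all large $x$, if $\l$ is algebraic and $\g$ is not Liouville over $\Q(\l)$. This gives logarithmic Fourier decay. The main cases are those of \emph{Pisot} and \emph{Salem} numbers. Together, these are the real algebraic integers $\l>1$ whose other conjugates lie in the closed unit disc, and they include the integers $b\ge2$. When $\g$ is Liouville the decay can be arbitrarily slow \cite{BB}. See \cite{Sah} for a survey.

For algebraic $\g$ one expects \eqref{eq:VY} to be very far from the truth. But already for $\l=b$ and $x=b^N$, an improvement is a statement about a classical problem: how often do consecutive digits of a number such as $\sqrt2$ differ? Borel's conjecture on normality predicts that this happens a positive proportion of the time. The best general result that we know is the following application of the Quantitative Subspace Theorem.

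\begin{thm}[Bugeaud--Evertse \cite{BE}]\label{th:BE}
Let $b\ge2$ be an integer and let $\g=\sum_{n\ge1}d_nb^{-n}$, $d_n\in\{0,\ldots,b-1\}$, be an irrational algebraic number. There is $c>0$ such that for all large $N$,
\[
\#\{n\le N:d_n\ne d_{n+1}\}\ge c\,\frac{(\log N)^{3/2}}{(\log\log N)^{1/2}}.
\]
\end{thm}

Bugeaud \cite{Bug} obtained a bound of the same shape in Pisot and Salem bases. More is known about the number of \emph{non-zero} digits: Bailey, Borwein, Crandall and Pomerance \cite{BBCP} bounded it below by a power of $N$. Their argument needs the digits to be non-negative, so that nothing cancels when the expansion is raised to a power. Digit changes are the non-zero terms of the signed sequence $d_{n+1}-d_n$, and there cancellation is possible. Kaneko \cite{Kan} adapted their method to digit changes for a special class of algebraic numbers, defined by a divisibility condition on the minimal polynomial. That class contains no algebraic integers.

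\subsection{Results in this paper}
Our main result allows arbitrary signs and applies to every algebraic number outside $\Q(\l)$.

\begin{thm}\label{th:main}
Let $\l$ be a Pisot or Salem number and let $(a_n)_{n\ge0}$ be a bounded sequence of integers. Suppose that $\g=\sum a_n\l^{-n}$ is algebraic and does not belong to $\Q(\l)$. Then, for every $A>0$ and all sufficiently large $N$,
\[
\#\{n\le N:a_n\ne0\}>(\log N)^A.
\]
\end{thm}

In particular, the exponent $3/2$ in Theorem \ref{th:BE} can be replaced by any number.

\begin{cor}\label{cr:digits}
Let $b\ge2$ be an integer and let $\g=\sum_{n\ge1}d_nb^{-n}$ be the base $b$ expansion of an irrational algebraic number. For every $A>0$,
\[
\lim_{N\to\infty}\frac{\#\{n\le N:d_n\ne d_{n+1}\}}{(\log N)^A}=\infty.
\]
\end{cor}

\begin{cor}\label{cr:trans}
Let $b\ge2$ be an integer, let $(u_j)$ be a bounded sequence of non-zero integers, and let $n_1<n_2<\ldots$ be positive integers with $n_{j+1}-n_j\to\infty$. Suppose that for some $\eta>0$ we have $n_j\ge\exp(j^\eta)$ for infinitely many $j$. Then $\sum u_jb^{-n_j}$ is transcendental.
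\end{cor}

The method of \cite{BE} reaches $\eta>2/3$. We next return to the setting of \cite{VY}.

\begin{cor}\label{cr:DC}
Let $\l$ be a Pisot or Salem number. There is $\e>0$ such that for every algebraic $\g>0$ outside $\Q(\l)$, every $A>0$ and all large $N$,
\[
\DC(\g\l^N,\l,\e)>(\log N)^A.
\]
\end{cor}

\begin{cor}\label{cr:Fourier}
Let $\l$ be a Pisot or Salem number. Let $\mu$ be the self-similar measure of the maps $x\mapsto\l^{-l_i}x+t_i$, $i=1,\ldots,k$, and a positive probability vector, where $l_i\in\Z_{>0}$ and $\gcd(l_1,\ldots,l_k)=1$. Suppose that $t_1=0$, and that $t_2,t_3$ are non-zero algebraic numbers with $t_2/t_3\notin\Q(\l)$. Then, for every real algebraic $\omega\ne0$ and every $A>0$,
\[
|\wh\mu(\xi)|\le\exp\big(-(\log\log|\xi|)^A\big)\qquad\text{for $\xi=\omega\l^N$ and all large $N$.}
\]
\end{cor}

The bound in \cite[Corollary 1.8]{VY} corresponds to $A=1$, with a small constant in the exponent.

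\begin{rem}
We point out two limitations. Unlike \eqref{eq:VY}, the last two corollaries are not uniform over all real frequencies. They concern geometric progressions with algebraic initial term. Also, the method does not give a power of $N$ in Theorem \ref{th:main}.
\end{rem}

\subsection{A result on idempotents}
We deduce Theorem \ref{th:main} from a statement about polynomials over a finite field. The $n$-th \emph{partial sum} of $\sum c_jz^j$ is $c_0+\ldots+c_n$.

\begin{thm}\label{th:idem}
Let $A\in\Z_{>0}$ and put $r=20(A+3)$. Let $E$ be a finite field of characteristic $p>4^r$, and let $N$ be sufficiently large in terms of $A$ and $|E|$. Let $e\in E[z]$ have at most $(\log N)^A$ non-zero coefficients. Suppose that the $n$-th partial sum of $e^2-e$ vanishes for all but at most $(\log N)^A$ of the integers $0\le n<N$.

Then there is $c\in E$ such that the $n$-th partial sum of $e$ equals $c$ for all but at most $N^{3/4}$ of the integers $0\le n<N$.
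\end{thm}

Some condition on $p$ is needed. In characteristic $2$, the series $e=\sum_{i\ge0}(z^{2\cdot2^i}+z^{3\cdot2^i})$ satisfies $e^2-e=z^2+z^3$, but its partial sums take each of the values $0$ and $1$ a positive proportion of the time.

Several ingredients of the proof have precedents. The idea of substituting a sparse expansion into the minimal polynomial comes from \cite{BBCP}. Applying the Frobenius map to an idempotent is a device from the theory of group rings \cite{Zal,For}. Berarducci's theorem \cite{Ber}, that germs of generalized power series in characteristic $0$ form a domain, suggested looking at the terms of $e^2$ that involve the most scales. The last step uses the leading word argument for shuffle algebras, as in \cite{Rad}.

\subsection{Organization of the paper}
Section \ref{sc:red} reduces Theorem \ref{th:main} to Theorem \ref{th:idem}. The proof of Theorem \ref{th:idem} occupies Sections \ref{sc:scale}--\ref{sc:Ramsey}. The corollaries are derived in Section \ref{sc:appl}.

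\section{Reduction modulo a prime}\label{sc:red}

In this section we assume Theorem \ref{th:idem} and deduce Theorem \ref{th:main}.

We identify $\sum c_nz^n\in E[z]$ with $\sum c_n\delta_n$. Thus polynomials lie in the ring of finitely supported $E$-valued measures on $[0,\infty)$, with convolution as the product. For such a measure $\alpha$, let $|\alpha|$ be its number of atoms and put $S_\alpha(x)=\alpha((-\infty,x])$. Let $\|\alpha\|_N$ be the Lebesgue measure of $\{x\in[0,N):S_\alpha(x)\ne0\}$. For a polynomial and an integer $N$, this counts non-zero partial sums. Since $S_{\alpha\beta}(x)=\sum_y\beta(\{y\})S_\alpha(x-y)$, we have
\begin{equation}\label{eq:norm}
\|\alpha+\beta\|_N\le\|\alpha\|_N+\|\beta\|_N,\qquad\|\alpha\beta\|_N\le|\beta|\,\|\alpha\|_N.
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:main}]
We may take $A$ to be an integer. Suppose that $\#\{n\le N:a_n\ne0\}\le(\log N)^A$ for some large $N$. Put $L=\Q(\l)$. Let $F\in\cO_L[Y]$ be irreducible over $L$ with $F(\g)=0$, and let $D\ge2$ be its degree. Write
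\[
F\Big(\sum_n a_nz^n\Big)=\sum_j g_jz^j,\qquad g_j\in\cO_L.
\]
Then $\sum g_j\l^{-j}=0$, and all conjugates of $g_j$ are $O((j+1)^D)$. Only $O((\log N)^{AD})$ of the $g_j$ with $j\le N$ are non-zero.

Suppose that $n<N$ and that $g_j=0$ for $n<j\le n+\ell$, where $\ell\le N$. Consider the algebraic integer
\[
\sum_{j\le n}g_j\l^{n-j}=-\sum_{j>n+\ell}g_j\l^{n-j}.
\]
The right side shows that it is $O(N^D\l^{-\ell})$. The left side shows that its images under the other embeddings of $L$ are $O(N^{D+1})$, because $\l$ is Pisot or Salem. If $\ell$ is a sufficiently large multiple of $\log N$, its norm is less than $1$ in absolute value, so it vanishes. Therefore
\begin{equation}\label{eq:vanish}
\sum_{j\le n}g_j\l^{-j}=0\quad\text{for all but $O((\log N)^{AD+1})$ integers $0\le n<N$.}
\end{equation}

By a theorem of Jordan, the Galois group of $F$ over $L$ contains an element that fixes no root. By Chebotarev's theorem, there are therefore infinitely many primes $\fp$ of $L$ such that the reduction $\bar F$ has no root in $\cO_L/\fp$; see \cite{Ser}. Put $A_1=2AD+2$. Fix such a $\fp$ with residue characteristic greater than $4^{20(A_1+3)}$, not dividing $\l$, the leading coefficient of $F$ or its discriminant. Let $E$ be the splitting field of $\bar F$ over $\cO_L/\fp$. These choices do not depend on $N$.

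Let $P$ be the reduction of $\sum_{n<N}a_n\l^{-n}z^n$ modulo $\fp$. By \eqref{eq:vanish},
\[
\|\bar F(P)\|_N=O((\log N)^{AD+1}).
\]
For each root $\theta$ of $\bar F$, let $\Lambda_\theta\in E[Y]$ be the polynomial of degree $D-1$ that equals $1$ at $\theta$ and $0$ at the other roots. Then $\bar F$ divides $\Lambda_\theta^2-\Lambda_\theta$. By \eqref{eq:norm}, the polynomial $e_\theta=\Lambda_\theta(P)$ satisfies the hypotheses of Theorem \ref{th:idem} with $A_1$ in place of $A$.

We have $P=\sum_\theta\theta e_\theta$, so there is $c\in E$ with $\|P-c\|_N\le DN^{3/4}$. In particular $c$ is a partial sum of $P$, and so $c\in\cO_L/\fp$. Now $\bar F(P)-\bar F(c)$ is the product of $P-c$ and a polynomial of degree $D-1$ in $P$. Hence \eqref{eq:norm} gives $\|\bar F(c)\|_N<N$. As $\bar F(c)$ is a constant, this means that $\bar F(c)=0$, contrary to the choice of $\fp$.
\end{proof}

\section{Scale invariance}\label{sc:scale}

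We now begin the proof of Theorem \ref{th:idem}. We suppose that $e$ satisfies its hypotheses but not its conclusion, and put $q=|E|$. We fix an integer $K\ge2$ depending only on $A$ and $q$, which is specified in Section \ref{sc:Ramsey}. Implied constants may depend on $A$ and $q$, and $N$ is large.

Here is the plan. We arrange the support of $e$ in a tree according to distances. This tree has about $\log N$ levels and at most a power of $\log N$ leaves, so a typical leaf branches off substantially at only boundedly many levels. The Frobenius map shows that no level is preferred. Two independent leaves therefore branch at different levels, and the other ways of writing their sum merely redistribute these levels. Finally, Ramsey's theorem produces a sum all of whose representations contribute the same amount to $e^2$. These contributions cannot cancel in large characteristic.

\begin{lma}\label{lm:Frob}
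There is a step function $w:(0,\infty)\to E$ such that $w(qx)=w(x)$ for all $x$, each interval $[x,qx)$ contains at most $(\log N)^A+1$ jumps of $w$, and $w=S_e$ on $(0,N)$ outside a set of measure at most $q(\log N)^{Aq}$.
\end{lma}

\begin{proof}
We have $e(z)^q=e(z^q)$, so $S_{e^q}(x)=S_e(x/q)$. Also $e^q-e=(e^2-e)(1+e+\ldots+e^{q-2})$. By \eqref{eq:norm}, the set
\[
\Omega=\{x\in[0,N):S_e(x)\ne S_e(x/q)\}
\]
has measure at most $q(\log N)^{Aq}$. Let $w$ be the function that is invariant under multiplication by $q$ and agrees with $S_e$ on $[N/q,N)$. If $0<x<N$ and $w(x)\ne S_e(x)$, then $x\in\bigcup_{j\ge1}q^{-j}\Omega$. The measure of this union is at most that of $\Omega$.
\end{proof}

Let $Q$ be the least power of $q$ exceeding $(\log N)^{A(q+3)+5}$, and put
\[
T=\lfloor\log N/\log Q\rfloor,\quad M=(\log N)^{A+2},\quad B=\lfloor T^{1/2}\rfloor,\quad h=\lfloor T^{1/4}\rfloor.
\]
Note that $M\le T^{A+3}$.

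Set $w=0$ on $(-\infty,0)$, and let $Z$ consist of $0$ and the jumps of $w$. A \emph{gap} is a component of $\R\setminus Z$. For $\s\in\Z$, a \emph{$\s$-cluster} is a component of the set that remains when all gaps longer than $Q^\s$ are removed from $\R$. Its \emph{mass} is the value of $w$ on the gap to its right minus the value on the gap to its left.

The mass of a $\s$-cluster is the sum of the masses of the $(\s-1)$-clusters in it. In particular, a cluster of non-zero mass contains one of non-zero mass at each lower level. Multiplication by $Q$ maps $\s$-clusters to $(\s+1)$-clusters and preserves mass.

Every $\s$-cluster has length at most
\begin{equation}\label{eq:diam}
3q(\log N)^AQ^\s\le Q^{\s+1}/(100K).
\end{equation}
Indeed, if its right endpoint is $x$, then $[x/q,x]$ contains at most $(\log N)^A+2$ points of $Z$. So the part of the cluster in $[x/q,x]$ has length at most $((\log N)^A+3)Q^\s$, and this part accounts for at least half of its length.

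For $\s\ge0$, at most $M$ of the $\s$-clusters meet $[0,N]$. This is because all but one of them begin at a point of $Z\cap(1,N]$.

Let $\cP(s,t)$ be the set of $s$-clusters of non-zero mass contained in $[0,Q^t]$. By scale invariance $|\cP(s,t)|=g(t-s)$ for a non-decreasing function $g$.

\begin{lma}\label{lm:size}
For $1\le s\le T/3$, we have $T/7\le g(T-s)\le M$.
\end{lma}

\begin{proof}
We have just seen the upper bound. Put $\s=\lfloor T/2\rfloor$. The $\s$-clusters meeting $[0,N]$ have total length at most $N^{2/3}$. Suppose that $w$ had the same value on all gaps longer than $Q^\s$ that meet $(0,N)$. Then Lemma \ref{lm:Frob} would give the conclusion of Theorem \ref{th:idem}, which we assumed to fail.

So there is a $\s$-cluster $[x,y]\subset(0,N)$ of non-zero mass. We have $x>Q^\s$, hence $y<Qx$ by \eqref{eq:diam}. The clusters $Q^{-i}[x,y]$, $1\le i\le\s-s$, are therefore disjoint, and each contains an element of $\cP(s,T)$.
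\end{proof}

The interval $[1,T/3]$ contains $\gg T^{1/4}$ consecutive steps of length $hB$. By Lemma \ref{lm:size} and the pigeonhole principle, there is an integer $s\ge1$ with $s+hB\le T/3$ and
\begin{equation}\label{eq:stable}
g(T-s-hB)\ge(1-\kappa)g(T-s),\qquad\kappa=O(T^{-1/4}\log T).
\end{equation}
We fix this $s$ and put $\cP=\cP(s,T)$. We identify each element of $\cP$ with its left endpoint and call it a \emph{point}. Write $f(a)\ne0$ for the mass of $a\in\cP$, and put $f=\sum_{a\in\cP}f(a)\delta_a$.

On $[0,Q^T)$ we have $S_f=w$ outside the $s$-clusters. By Lemma \ref{lm:Frob} and \eqref{eq:diam},
\[
\|f-e\|_{Q^T}\le q(\log N)^{Aq}+3qM(\log N)^AQ^s.
\]
Since $f^2-f=(e^2-e)+(f-e)(f+e-1)$, the choice of $Q$ and \eqref{eq:norm} give
\begin{equation}\label{eq:R}
\|f^2-f\|_{Q^T}<R:=Q^{s+1}.
\end{equation}

For $a\in\cP$ and $\s\ge s$, let $m(a,\s)$ be the number of points of $\cP$ in the $\s$-cluster of $a$. The next lemma says that no scale is preferred.

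\begin{lma}\label{lm:diffuse}
For every $\s\ge s$,
\[
D(\s):=\frac1{|\cP|}\sum_{a\in\cP}\Big(1-\frac{m(a,\s)}{m(a,\s+B)}\Big)\ll T^{-1/4}\log T.
\]
\end{lma}

\begin{proof}
Since $1-x\le-\log x$, we have $\sum_{i=0}^{h-1}D(\s+iB)\le\log M$. So it is enough to show that $|D(\s+k)-D(\s)|\le4\kappa$ for $0\le k\le hB$.

Let $\mathcal B$ be a finite collection of clusters of a common level at most $\s$. Let $G_\s(\mathcal B)$ be the sum in the lemma, without the normalization, formed with $\mathcal B$ in place of $\cP$. A $(\s+B)$-cluster whose $\s$-clusters contain $n_1,n_2,\ldots$ elements of $\mathcal B$ contributes $\sum n_i-\sum n_i^2/\sum n_i$. Hence adding or removing one element changes $G_\s(\mathcal B)$ by at most $2$.

By scale invariance, $G_\s(\cP)=G_{\s+k}(\cP(s+k,T+k))$. By \eqref{eq:stable}, removing at most $\kappa|\cP|$ elements from $\cP(s+k,T+k)$ leaves $\cP(s+k,T)$. Replace each remaining cluster by an $s$-cluster of non-zero mass inside it. This does not change $G_{\s+k}$. Adding at most $\kappa|\cP|$ elements, we arrive at $\cP$.
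\end{proof}

We now keep only every $B$-th scale. Given $\s_0\in\{s+1,\ldots,s+B\}$, put $\s_j=\s_0+jB$. Call $a\in\cP$ \emph{regular} if
\[
a\le Q^{T-1},\qquad m(a,\s_0)=1,\qquad m(a,\s_j)>\tfrac12m(a,\s_j+2)\ \text{ for all $j\ge0$}.
\]

By \eqref{eq:stable}, the first condition fails for at most $\kappa|\cP|$ points. Also by \eqref{eq:stable}, the points occupy at least $(1-\kappa)|\cP|$ different $\s_0$-clusters, so the second fails for at most $2\kappa|\cP|$ points. For each $a$, at most $2\log_2M$ integers $\s\ge s$ satisfy $m(a,\s)\le\frac12m(a,\s+2)$. Averaging over $\s_0$, we can therefore fix $\s_0$ so that the proportion of irregular points is $O(T^{-1/4}\log T)$.

A \emph{cell of level $j$} is a non-empty intersection of $\cP$ with a $\s_j$-cluster. The cells form a tree, with a single cell at each large level. Put $\rho_j=Q^{\s_j+1}$. We record the geometric properties that we need.
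\begin{itemize}
\item Cells of level $j$ have diameter at most $\rho_j/(100K)$.
\item Regular points in distinct cells of level $j$ are more than $Q\rho_j$ apart.
\item The level $0$ cell of a regular point is a singleton, and $\rho_0\ge QR$.
\end{itemize}
The second property holds because two distinct cells cannot each contain more than half of the points of one $(\s_j+2)$-cluster.

Put $m_j(a)=m(a,\s_j)$, $d_j(a)=m_j(a)/m_{j-1}(a)$ and $\eta=T^{-1/10}$. We say that $a$ is \emph{quiet} at level $j\ge1$ if $m_{j-1}(a)>(1-\eta)m_j(a)$, and \emph{active} otherwise. Since $\prod_jd_j(a)\le M$, each point is active at no more than $\eta^{-1}\log M$ levels, and
\begin{equation}\label{eq:r}
\#\{j:d_j(a)\ge\eta^{-1/2}\}\le20(A+3)=r.
\end{equation}
By Lemma \ref{lm:diffuse} and Markov's inequality, for each fixed $j$,
\begin{equation}\label{eq:active}
\text{the proportion of points active at level $j$ is $O(T^{-3/20}\log T)$.}
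\end{equation}

\section{Representations of a typical sum}\label{sc:sums}

For $c=(c_1,\ldots,c_K)\in\cP^K$, write $\Sigma c=c_1+\ldots+c_K$. The following proposition contains everything about $\cP$ that is used later.

\begin{prop}\label{pr:labels}
There are $X\in\cP^K$ and sets $J(a)\subset\Z_{>0}$, $a\in\cP$, each with at most $r$ elements, with the following properties. Call $c\in\cP^K$ a \emph{representation} if $|\Sigma c-\Sigma X|\le3KR$.
\begin{enumerate}
\item For every representation $c$, the sets $J(c_1),\ldots,J(c_K)$ are pairwise disjoint and their union is $\bigcup_iJ(X_i)$.
\item If $a$ and $a'$ each occur in some representation and $J(a)=J(a')$, then $a=a'$.
\item For every representation $c$, there is a set $\cR\subset\cP^2$ containing $(c_1,c_2)$ such that $|b+b'-c_1-c_2|\le3R$ for all $(b,b')\in\cR$, and
\[
\sum_{(b,b')\in\cR}f(b)f(b')=0.
\]
\end{enumerate}
\end{prop}

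We call $J(a)$ the \emph{label} of $a$. Before proving the proposition, we show that most tuples have a simple branching pattern.

Let $\nu$ be the law of the sum of $K-1$ independent uniform points of $\cP$. For $y$ in its support, call a level $j\ge1$ \emph{light} for $y$ if
\[
\nu([y-\rho_{j-1},y+\rho_{j-1}])\le\tfrac12\nu([y-\rho_j,y+\rho_j]).
\]
As $\nu(\{y\})\ge M^{-K}$, at most $K\log_2M$ levels are light for $y$.

Call $c\in\cP^K$ \emph{good} if, for each $i$, the point $c_i$ is regular and is quiet at
\begin{itemize}
\item every level at which some $c_{i'}$ with $i'\ne i$ is active, and
\item every level that is light for $\Sigma c-c_i$.
\end{itemize}
This notion is invariant under permutations of the coordinates. There are $O(T^{1/10}\log T)$ such levels, and they depend only on the coordinates other than $c_i$. So, by \eqref{eq:active}, the proportion of tuples that are not good is $O(T^{-1/21})$.

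\begin{lma}\label{lm:branch}
Let $c,c'$ be good, with $|\Sigma c-\Sigma c'|\le2\rho_{j-1}$. Suppose that $c_1$ and $c_1'$ lie in the same cell of level $j$ but in distinct cells of level $j-1$. Then exactly one of them is quiet at level $j$. If $c_1$ is the quiet one, then $d_j(c_1')>\eta^{-1}$, and $j$ is light for $\Sigma c-c_1$.
\end{lma}

\begin{proof}
The two points cannot both be quiet, since $\eta<1/2$. Say $c_1'$ is active. Put $y=\Sigma c-c_1$ and $y'=\Sigma c'-c_1'$. Since $Q\rho_{j-1}<|c_1-c_1'|\le\rho_j/100$, we have
\[
2\rho_{j-1}<|y-y'|\le\rho_j/2.
\]
So the intervals of radius $\rho_{j-1}$ about $y$ and $y'$ are disjoint, and both lie in each of the intervals of radius $\rho_j$ about $y$ and $y'$. Hence $j$ is light for $y$ or for $y'$.

It is not light for $y'$, because $c'$ is good and $c_1'$ is active. So it is light for $y$, and $c_1$ is quiet because $c$ is good. It follows that $m_{j-1}(c_1')<\eta m_j(c_1')$.
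\end{proof}

A \emph{box of level $j$} is a product of $K$ cells of level $j$. Any two boxes are nested or disjoint. Put
\[
\Delta=(r+K\log_2M+1)^{rK}.
\]
This tends to infinity with $N$ and is bounded by a power of $\log T$.

\begin{lma}\label{lm:count}
Let $x\in\R$. Consider a family of pairwise disjoint boxes, possibly of different levels. Suppose that each box of level $j$ in the family contains a good $c$ with $|\Sigma c-x|\le\rho_j$. Then the family has at most $\Delta$ members. In particular, at most $\Delta$ good tuples satisfy $|\Sigma c-x|\le\rho_0$.
\end{lma}

\begin{proof}
Call a cell of level $j$ \emph{admissible} if it contains $c_1$ for some good $c$ with $|\Sigma c-x|\le\rho_j$. The parent of an admissible cell is admissible, so these cells form a subtree. By Lemma \ref{lm:branch}, a cell has at most two admissible children. If it has two, the points of one are quiet and those of the other are active.

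Take a leaf of this subtree, and a good $c$ showing that it is admissible. Consider the branchings of the subtree on the path from the root to this leaf. Where the path takes the active child we have $d_j(c_1)>\eta^{-1}$, and by \eqref{eq:r} this happens at most $r$ times. Where it takes the quiet child, the level is light for $\Sigma c-c_1$, and this happens at most $K\log_2M$ times.

Number the branchings along the path in order. The leaf is determined by the numbers of those at which the active child is taken. So there are at most $(r+K\log_2M+1)^r$ leaves.

All $K$ factors of a box in our family are admissible. Choose a leaf below each factor. Disjoint boxes give different $K$-tuples of leaves, which proves the first claim. The second follows because the level $0$ box of a good tuple is a singleton.
\end{proof}

Put $m_j(c)=\prod_im_j(c_i)$, which is the size of the level $j$ box of $c$. We next show that this size is nearly the same for all representations of a typical sum. Say that a box of level $j$ is \emph{dominated} if it contains a good $c$ for which there is a good $c'$ with
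\[
|\Sigma c-\Sigma c'|\le3KR,\qquad m_j(c')>\Delta^3m_j(c).
\]

\begin{lma}\label{lm:dom}
At most $\Delta^{-2}|\cP|^K$ tuples lie in dominated boxes.
\end{lma}

\begin{proof}
The maximal dominated boxes $v$ are pairwise disjoint. For each of them fix $j,c,c'$ as in the definition, and let $v'$ be the level $j$ box of $c'$. If $x\in v'$, then
\[
|\Sigma c-\Sigma x|\le3KR+\rho_j/100\le\rho_j.
\]
By Lemma \ref{lm:count}, a given $x\in\cP^K$ therefore lies in $v'$ for at most $\Delta$ of the boxes $v$. Hence
\[
\sum_v|v|\le\Delta^{-3}\sum_v|v'|\le\Delta^{-2}|\cP|^K.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:labels}]
Call $c\in\cP^K$ \emph{exceptional} if it is not good, or lies in a dominated box, or satisfies $|c_1+c_2-a|\le3R$ for some $a\in\cP$.

In the last case $\Sigma c$ is within $3R$ of a sum of $K-1$ points. By Lemma \ref{lm:count}, at most $\Delta|\cP|^{K-1}$ good tuples are of this kind. Since $|\cP|\ge T/7$, the proportion of exceptional tuples is at most $\Delta^{-2}+O(T^{-1/21})$.

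By Lemma \ref{lm:count} again, each exceptional $c$ satisfies $|\Sigma c-\Sigma X|\le3KR$ for at most $\Delta$ good tuples $X$. As
\[
\Delta\big(\Delta^{-2}+O(T^{-1/21})\big)\to0,
\]
we can fix a good $X$ none of whose representations is exceptional.

By \eqref{eq:r}, at most $Kr$ of the numbers $d_j(X_i)$ lie in $[\eta^{-1/2},\eta^{-1}]$. Since $\Delta$ is bounded by a power of $\log T$, there is $\Theta$ such that
\[
[\Theta/(2\Delta^6),\,2\Delta^6\Theta]\subset[\eta^{-1/2},\eta^{-1}]
\]
and the interval on the left contains none of these numbers. Define
\[
J(a)=\{j:d_j(a)\ge\Theta\}.
\]
Then $|J(a)|\le r$ by \eqref{eq:r}.

(1) Let $c$ be a representation. It is good, so at most one of its coordinates is active at any level. Thus the labels $J(c_i)$ are disjoint, and
\[
\max_id_j(c_i)\le\frac{m_j(c)}{m_{j-1}(c)}\le2\max_id_j(c_i).
\]
The same holds for $X$. Neither tuple lies in a dominated box, so $\Delta^{-3}\le m_j(c)/m_j(X)\le\Delta^3$ for all $j$. Hence $\max_id_j(c_i)$ and $\max_id_j(X_i)$ differ by a factor of at most $2\Delta^6$. By the choice of $\Theta$, one of them is at least $\Theta$ if and only if the other is.

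(2) Permuting coordinates, we may assume that $a=c_1$ and $a'=c_1'$ for representations $c,c'$. Suppose that $a\ne a'$, and let $j$ be the least level at which they share a cell. Then $j\ge1$, as they are regular. By Lemma \ref{lm:branch}, one of $d_j(a),d_j(a')$ is less than $(1-\eta)^{-1}<\Theta$ and the other exceeds $\eta^{-1}\ge\Theta$. So $J(a)\ne J(a')$.

(3) Put $n=c_1+c_2\le2Q^{T-1}$. By \eqref{eq:R}, the function $S_{f^2-f}$ vanishes at some $x\in[n-3R,n-R]$ and at some $y\in[n+R,n+3R]$. So $f^2$ and $f$ give the same mass to $(x,y]$. This mass is zero, because no point of $\cP$ is within $3R$ of $n$. Take $\cR=\{(b,b')\in\cP^2:x<b+b'\le y\}$.
\end{proof}

\section{A sum without cancellation}\label{sc:Ramsey}

We finish the proof of Theorem \ref{th:idem} by showing that Proposition \ref{pr:labels} leads to a contradiction when $K$ is large.

For a non-empty $U\subset\{1,\ldots,K\}$, let $\cC(U)$ be the set of points that occur in some tuple $(c_i)_{i\in U}$ of points of $\cP$ with
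\begin{equation}\label{eq:U}
\Big|\sum_{i\in U}c_i-\sum_{i\in U}X_i\Big|\le3R(|U|-1).
\end{equation}
Appending $X_i$ for $i\notin U$ turns such a tuple into a representation. Hence $J(a)\subset\bigcup_{i\in U}J(X_i)$ for $a\in\cC(U)$. Also $\cC(U)\subset\cC(U')$ whenever $U\subset U'$. Put $\cC=\cC(\{1,\ldots,K\})$.

We encode labels as words. Listing the elements of $J(X_i)$ in increasing order identifies each subset of $J(X_i)$ with a subset of $\{1,\ldots,r\}$. The \emph{letters} are the non-empty subsets of $\{1,\ldots,r\}$, ordered in any fixed way. For $a\in\cC$ put
\[
\supp a=\{i:J(a)\cap J(X_i)\ne\emptyset\}.
\]
Let $\word(a)$ be the sequence of letters $J(a)\cap J(X_i)$, $i\in\supp a$, in increasing order of $i$. It has length at most $r$. By Proposition \ref{pr:labels}(2), a point of $\cC$ is determined by its support and its word. Let $W$ be the number of words of length at most $r$.

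Colour each non-empty $U\subset\{1,\ldots,K\}$ with $|U|\le2^W$ by the following two sets:
\begin{itemize}
\item the set of pairs (positions of $\supp a$ within $U$, $\word(a)$) for $a\in\cC(U)$;
\item the set of pairs $(\word(a),f(a))$ for $a\in\cC$ with $\supp a=U$.
\end{itemize}
The number of colours is bounded in terms of $r$ and $q$ alone. By Ramsey's theorem we can choose $K$, depending only on $r$ and $q$, so that for every such colouring there is a set $H$ of size $2^W$ whose subsets are coloured according to their size. This is the value of $K$ that we fixed in Section \ref{sc:scale}.

For points $a\in\cC$ with $\supp a\subset H$, the value $f(a)$ now depends only on $\word(a)$. Moreover, for $U\subset H$ of size $u$, the set
\[
\cW_u=\{\word(a):a\in\cC(U)\}
\]
depends only on $u$. These sets are non-empty, increase with $u$ and have at most $W$ elements. So there is a power of two $u$ with $2u\le2^W$ and $\cW_u=\cW_{2u}$.

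Let $m$ be the greatest length of a word in $\cW_u$, and let $\tau$ be the lexicographically largest word of that length in $\cW_u$. A \emph{shuffle} of two words is a word obtained by interleaving them while preserving the order within each. Let $\zeta$ be the lexicographically largest shuffle of $\tau$ with $\tau$.

There are disjoint $U,U'\subset H$ of size $u$, and points $a\in\cC(U)$ and $a'\in\cC(U')$ with word $\tau$, whose supports interleave so as to spell $\zeta$. Indeed, by the first part of the colouring, $\tau$ occurs at the same relative positions in every subset of $H$ of size $u$. Any prescribed interleaving of these positions extends to an interleaving of two ordered sets of size $u$, and this can be realized inside $H$.

Combine tuples as in \eqref{eq:U} containing $a$ and $a'$, and append the remaining $X_i$. This gives a representation containing $a$ and $a'$ as two of its coordinates. After permuting the coordinates, Proposition \ref{pr:labels}(3) provides a set $\cR\ni(a,a')$ with
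\begin{equation}\label{eq:zero}
\sum_{(b,b')\in\cR}f(b)f(b')=0.
\end{equation}

Let $(b,b')\in\cR$. Replacing $a,a'$ by $b,b'$ in the combined tuple gives an error of at most $3R(2u-2)+3R$ in \eqref{eq:U} for $U\cup U'$. So $b,b'\in\cC(U\cup U')$, and their words lie in $\cW_{2u}=\cW_u$. By Proposition \ref{pr:labels}(1),
\[
J(b)\sqcup J(b')=J(a)\sqcup J(a').
\]

Thus $\supp b\cup\supp b'=\supp a\cup\supp a'$, which has $2m$ elements. Each of $\supp b$ and $\supp b'$ has at most $m$ elements, so they are disjoint and have exactly $m$ elements each. No letter is therefore split between $b$ and $b'$, and $\zeta$ is a shuffle of $\word(b)$ and $\word(b')$.

Both of these words are lexicographically at most $\tau$. If one were smaller, substituting $\tau$ for both in the same positions would give a shuffle of $\tau$ with $\tau$ that is larger than $\zeta$. Hence $\word(b)=\word(b')=\tau$, and so $f(b)=f(b')=f(a)$.

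The pair $(b,b')$ is determined by the subset $\supp b$ of $\supp a\cup\supp a'$. It follows that
\[
1\le|\cR|\le4^m\le4^r<p.
\]
The left side of \eqref{eq:zero} equals $|\cR|f(a)^2$, which is not zero in $E$. This contradiction proves Theorem \ref{th:idem}.\qed

\section{Applications of Theorem \ref{th:main}}\label{sc:appl}

\subsection{Proof of Corollary \ref{cr:digits}}
Put $d_0=0$. Then
\[
(b-1)\g=\sum_{n\ge0}(d_{n+1}-d_n)b^{-n}
\]
is algebraic and irrational. Apply Theorem \ref{th:main} with $\l=b$ and $A+1$ in place of $A$.

\subsection{Proof of Corollary \ref{cr:trans}}
Suppose first that the sum is rational, with denominator $v$. Then $vb^{n_j}\sum_{i>j}u_ib^{-n_i}$ is an integer. It tends to $0$, and it is non-zero for large $j$ because its first term dominates. This is impossible, so the sum is irrational.

If $n_j\ge\exp(j^\eta)$ and $N=n_j$, then the series has $j\le(\log N)^{1/\eta}$ non-zero terms up to $N$. This happens for arbitrarily large $N$, so the sum is not algebraic by Theorem \ref{th:main}.

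\subsection{Proof of Corollary \ref{cr:DC}}
Let $\phi(z)=\sum_{i=0}^d\phi_iz^i\in\Z[z]$ be the minimal polynomial of $\l^{-1}$, and fix $0<\e<1/\sum|\phi_i|$. Write $\g\l^n=k_n+\e_n$ with $k_n\in\Z$ and $|\e_n|\le1/2$. Define integers $a_n$ by
\[
\sum_{n\ge0}a_nz^n=\phi(z)\sum_{n\ge0}k_nz^n=\frac{\g\phi(z)}{1-\l z}-\phi(z)\sum_{n\ge0}\e_nz^n.
\]
The first term on the right is a polynomial of degree $d-1$. So $a_n=-\sum_i\phi_i\e_{n-i}$ for $n\ge d$. Thus $(a_n)$ is bounded, and $a_n=0$ whenever $n\ge d$ and $|\e_{n-d}|,\ldots,|\e_n|\le\e$.

Evaluating at $z=\l^{-1}$ gives
\[
\sum a_n\l^{-n}=-\g\l^{-1}\phi'(\l^{-1}),
\]
which is algebraic and not in $\Q(\l)$. By Theorem \ref{th:main}, for every $A$ and all large $N$,
\begin{equation}\label{eq:DC}
\#\{0\le n\le N:\|\g\l^n\|>\e\}>(\log N)^A.
\end{equation}
All but boundedly many of these $n$ satisfy $\g\l^n\ge1$. Since $A$ is arbitrary, the corollary follows.

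\subsection{Proof of Corollary \ref{cr:Fourier}}
By \cite[Theorem 1.5 and Lemma 4.1]{VY}, for $i=2,3$ there are $C>0$ and a non-zero $\beta_i\in\Q(\l)$ such that, for all $\xi\in\R$,
\[
|\wh\mu(\xi)|\le\exp\Big(-C^{-1}\sum_{j>C}\|\beta_it_i\xi\l^{-j}\|^2\Big).
\]
Since $t_2/t_3\notin\Q(\l)$, at least one of the algebraic numbers $|\beta_it_i\omega|$ lies outside $\Q(\l)$. Apply \eqref{eq:DC} to this number, with $A+1$ in place of $A$. For $\xi=\omega\l^N$ and large $N$, the sum above is then at least $\e^2((\log N)^{A+1}-C-1)$. As $\log\log|\xi|=\log N+O(1)$, this proves the corollary.

\begin{thebibliography}{BBCP04}

\bibitem[BBCP04]{BBCP}
D. H. Bailey, J. M. Borwein, R. E. Crandall and C. Pomerance, \emph{On the binary expansions of algebraic numbers}, J. Th\'eor. Nombres Bordeaux \textbf{16} (2004), 487--518.

\bibitem[BB26]{BB}
S. Baker and A. Banaji, \emph{Self-similar and self-conformal measures with slow Fourier decay}, arXiv:2602.05593.

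\bibitem[Ber00]{Ber}
A. Berarducci, \emph{Factorization in generalized power series}, Trans. Amer. Math. Soc. \textbf{352} (2000), 553--577.

\bibitem[Bug09]{Bug}
Y. Bugeaud, \emph{On the $\beta$-expansion of an algebraic number in an algebraic base $\beta$}, Ergodic Theory Dynam. Systems \textbf{29} (2009), 1695--1703.

\bibitem[BE08]{BE}
Y. Bugeaud and J.-H. Evertse, \emph{On two notions of complexity of algebraic numbers}, Acta Arith. \textbf{133} (2008), 221--250.

\bibitem[For73]{For}
E. Formanek, \emph{Idempotents in Noetherian group rings}, Canad. J. Math. \textbf{25} (1973), 366--369.

\bibitem[Kan10]{Kan}
H. Kaneko, \emph{On the binary digits of algebraic numbers}, J. Aust. Math. Soc. \textbf{89} (2010), 233--244.

\bibitem[Rad79]{Rad}
D. E. Radford, \emph{A natural ring basis for the shuffle algebra and an application to group schemes}, J. Algebra \textbf{58} (1979), 432--454.

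\bibitem[Sah23]{Sah}
T. Sahlsten, \emph{Fourier transforms and iterated function systems}, arXiv:2311.00585.

\bibitem[Ser03]{Ser}
J.-P. Serre, \emph{On a theorem of Jordan}, Bull. Amer. Math. Soc. \textbf{40} (2003), 429--440.

\bibitem[VY22]{VY}
P. P. Varj\'u and H. Yu, \emph{Fourier decay of self-similar measures and self-similar sets of uniqueness}, Anal. PDE \textbf{15} (2022), 843--858; arXiv:2004.09358.

\bibitem[Zal72]{Zal}
A. E. Zalesskii, \emph{On a problem of Kaplansky}, Dokl. Akad. Nauk SSSR \textbf{203} (1972), 749--751.

\end{thebibliography}

\end{document}
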